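\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\lessapprox}

\title{Anomalous Dissipation at Fixed Viscosity for Compressible Navier--Stokes Equations:\\
Convex integration in the energy class beyond the exponent $9/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the unforced barotropic Navier--Stokes equations on the three-dimensional torus, with constant viscosities and a pressure that grows at most like $\rho^\gamma$, $\gamma<11/9$. We prove that every smooth approximate solution with a small residual is followed, for all time, by a continuum of exact renormalized weak solutions in the energy class. As a consequence there are weak solutions, satisfying the energy inequality from the initial time, which lose almost all their energy while viscosity dissipates almost none of it. The pressure need not be monotone and the viscous stress may be anisotropic. The range includes the interval $9/8<\gamma<11/9$, where global weak solutions are now known to exist by compactness. The solutions are built from a tree of small, dense and fast droplets, each one accelerated and held together by its descendants.
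\end{abstract}

\noindent{\bf Keywords.} Compressible Navier--Stokes, weak solutions, energy equality, anomalous dissipation, convex integration, non-monotone pressure, anisotropic viscous stress.

\smallskip
\noindent{\bf AMS classifications.} 35Q30, 35D30, 35A02, 76N10.

\section{Introduction}

The weak solutions of {\sc P.--L.~Lions} \cite{Li} and of {\sc E.~Feireisl, A.~Novotn\'y} and {\sc H.~Petzeltov\'a} \cite{FNP} are the compressible counterpart of Leray's solutions. They solve
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P(\rho)=\dv\cS(\nabla u),
\end{aligned}\right.
\end{equation}
in the class given by the energy: $\rho\in L^\infty_tL^\gamma_x$, $\rho|u|^2\in L^\infty_tL^1_x$ and $u\in L^2_tH^1_x$. Much work has gone into widening the set of constitutive laws for which they exist. {\sc D.~Bresch} and {\sc P.--E.~Jabin} \cite{BJ} treated non-monotone pressures and weakly anisotropic stresses. For $P=\rho^\gamma$ in dimension three, {\sc Y.~Liu} and {\sc P.~Zhang} \cite{LZ} recently reached $\gamma>9/8$.

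These theories provide an energy {\em inequality}. Whether it can be strict is a basic question about the solutions they produce. It asks whether the viscous term accounts for all the energy that a weak solution loses. For inviscid fluids convex integration gives solutions that lose energy spontaneously. For viscous fluids the bound on $\nabla u$ in $L^2$ is the main obstacle to that method.

We show that the obstacle can be overcome for \eqref{NS} when $\gamma<11/9$. Thus there is an interval of exponents in which both the compactness method and convex integration work in the energy class.

The article is organized in the following way.
\begin{itemize}
\item Section \ref{sec:classical} recalls the notion of solution and the known results.
\item Section \ref{sec:main} states the two theorems and discusses their limits.
\item Section \ref{sec:sketch} explains the method and the exponent $11/9$.
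\item Section \ref{sec:lemmas} contains elementary lemmas.
\item Section \ref{sec:packets} gives the basic step of the construction.
\item Sections \ref{sec:proof1} and \ref{sec:proof2} prove the theorems. An appendix lists the notations.
\end{itemize}

\section{Classical theory, recent results and open problems}\label{sec:classical}

\subsection{Energy and weak solutions}

We work on $\T^3=\R^3/\Z^3$. The viscous stress $\cS$ is a linear map from $3\times3$ matrices to symmetric matrices. The Newtonian case is $\cS(\nabla u)=\mu_1(\nabla u+\nabla u^T)+\mu_2\dv u\,\Id$. With $m=\rho u$ the momentum equation reads
\[
\partial_tm+\dv F(\rho,m)=0,\qquad
F(\rho,m)=\frac{m\otimes m}{\rho}+P(\rho)\,\Id-\cS\Big(\nabla\frac m\rho\Big).
\]
The energy and the dissipation rate are
\[
\mathcal E(t)=\int_{\T^3}\Big(\frac12\rho|u|^2+\rho\int_1^\rho\frac{P(z)}{z^2}\,dz\Big)dx,
\qquad \mathcal D(t)=\int_{\T^3}\cS(\nabla u):\nabla u\,dx.
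\]

\begin{defi}\label{def:sol}
A {\em solution in the energy class} is a distributional solution of \eqref{NS} with $\rho\ge0$, $\rho\in L^\infty_tL^\gamma_x$, $\rho|u|^2\in L^\infty_tL^1_x$ and $u\in L^2_{t,\rm loc}H^1_x$, such that
\[
\partial_tb(\rho)+\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0
\]
for every $b\in C^1([0,\infty))$ with $b'$ compactly supported. It is a {\em renormalized solution with bounded energy} on $[0,T]$ if, in addition, $\rho$ and $m$ are weakly continuous in time and
\begin{equation}\label{EI}
\mathcal E(t)+\int_0^t\mathcal D\le\mathcal E(0)\quad\text{for almost every }t\in(0,T).
\end{equation}
\end{defi}

The second notion is the one used in \cite{BJ}.

\subsection{What is known}

\noindent{\it Existence.} For $P=\rho^\gamma$ and Newtonian stress, global solutions exist for $\gamma\ge9/5$ by \cite{Li} and for $\gamma>3/2$ by \cite{FNP}. {\sc G.~Hong, H.~Peng} and {\sc C.~Zhu} \cite{HPZ} obtained $\gamma>4/3$ on the torus. The range $\gamma>9/8$ is obtained on $\R^3$ in \cite{LZ}, by showing that the kinetic energy of the approximations does not concentrate. The case $1\le\gamma\le9/8$ is open.

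\smallskip
\noindent{\it Energy equality.} It is known under additional integrability assumptions, see for instance \cite{Yu,CZZZ}.

\smallskip
\noindent{\it Non-uniqueness.} {\sc T.~D.~Do} and {\sc D.~Q.~Khai} \cite{DK} proved non-uniqueness of global finite-energy solutions for $\gamma>9/8$, from an unstable self-similar profile. Their local solutions satisfy the energy equality. Convex integration was applied to fractional shear viscosity by {\sc Y.~Li, P.~Qu, Z.~Zeng} and {\sc D.~Zhang} \cite{LQZZ}, and to classical viscosity by {\sc X.~Huang} and {\sc H.~Zhou} \cite{HZ}. These two constructions give no bound on $u$ in $L^2_tH^1_x$.

\section{Main results}\label{sec:main}

\subsection{Statements of the results}

\noindent{\bf I) Approximate solutions are followed by exact ones.}

\begin{theorem}\label{thm:shadow}
Let $1<\gamma<11/9$. There are an integer $M$ and a number $\theta>0$ such that for every $B\ge1$ there is $\zeta_0>0$ with the following property. Assume that $\cS$ has norm at most $B$, and that $P$ is smooth on $(0,\infty)$ with
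\begin{equation}\label{hypP}
|P^{(j)}(\rho)|\le B\rho^{\gamma-j}\qquad\text{for }\rho\ge\frac1{2B},\quad 0\le j\le M+1.
\end{equation}
Let $(\bar\rho,\bar m)$ be locally Lipschitz on $\R\times\T^3$, with $\bar\rho\ge1/B$ and $\sup_t\|(\bar\rho,\bar m)(t)\|_{C^{M+1}}\le B$. Suppose that
\[
\partial_t\bar\rho+\dv\bar m=0,\qquad \partial_t\bar m+\dv F(\bar\rho,\bar m)=\dv\bar E,
\]
where $\bar E$ is symmetric and $\sup_t\|\bar E(t)\|_{C^M}\le\zeta$ for some $\zeta\in(0,\zeta_0]$. Put $\bar u=\bar m/\bar\rho$ and fix $t_*\in\R$.

Then there is a continuum of distinct solutions of \eqref{NS} in the energy class on $\R\times\T^3$, all equal for $t\le t_*$, such that $\rho\ge\bar\rho-\zeta^\theta$ and, for every $t\in\R$,
\begin{equation}\label{close}
\begin{split}
\|(\rho-\bar\rho)(t)\|_{L^\gamma}+\|(m-\bar m)(t)\|_{L^1}
&+\|(\rho u\otimes u-\bar\rho\bar u\otimes\bar u)(t)\|_{L^1}\\
&+\|u-\bar u\|_{L^2(t,t+1;H^1)}\le\zeta^\theta .
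\end{split}
\end{equation}
Moreover $\rho\in C(\R;L^\gamma)$ and $m,\ \rho u\otimes u\in C(\R;L^1)$.
\end{theorem}

\noindent{\bf II) Anomalous dissipation.}

\begin{theorem}\label{thm:anomalous}
Let $P$ be smooth on $(0,\infty)$ with $|P^{(j)}(\rho)|\le C_j\rho^{\gamma-j}$ for $\rho\ge1$ and all $j\ge0$, where $1\le\gamma<11/9$. Let $\cS$ be arbitrary and let $\vartheta>0$. There are $T>0$ and initial data with $\rho_0\ge1/2$, $\int\rho_0=1$ and $0<\mathcal E(0)<\infty$, which have a continuum of renormalized solutions with bounded energy on $[0,T]$. For each of them $\mathcal E$ is continuous, \eqref{EI} holds at every time, and
\[
|\mathcal E(T)|+\int_0^T|\mathcal D|\,dt\le\vartheta\,\mathcal E(0).
\]
\end{theorem}

\subsection{Comments and comparison with previous results}

\noindent{I) \it Scope.} Only upper bounds are imposed on $P$ and $\cS$. The theorems therefore apply to the isothermal law, to non-monotone laws and to anisotropy of any size. The main case is $P=\rho^\gamma$ with $9/8<\gamma<11/9$ and Newtonian stress. We know of no earlier failure of the energy equality in that setting.

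\smallskip
\noindent{II) \it Relation with compactness.} The usual iteration replaces a given stress by a perturbation of arbitrarily high frequency, at arbitrarily small cost. With a bound on $\nabla u$ in $L^2$, this forces the kinetic energy to concentrate. For $\gamma>9/8$ that is the behaviour which \cite{LZ} rules out for the standard approximations. Our scheme instead ties the size of the stress to its scale. This is why the residual must be small and why the cost in \eqref{close} is only a power of it.

\smallskip
\noindent{III) \it Limits.} We do not settle existence for arbitrary data when $\gamma\le9/8$. We do not reach the exponents $7/5$ and $5/3$, and we do not claim that $11/9$ is optimal. The energy inequality is obtained in the form \eqref{EI} only, and we do not claim the differential form $\mathcal E'+\mathcal D\le0$. As a statement on non-uniqueness, the result of \cite{DK} is stronger for $\gamma>9/8$, since it is global in time and includes that form. The new conclusions here are \eqref{close} and the loss of energy.

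\smallskip
\noindent{IV) \it Borrowed ideas.} The framework is the convex integration of {\sc C.~De Lellis} and {\sc L.~Sz\'ekelyhidi} \cite{DS}, with the rank-one decomposition of {\sc J.~Nash} \cite{Na}. Concentration in space and temporal correctors come from \cite{BV,MS}, and concentration in time from \cite{CL}. A single moving block with variable speed and size was introduced by {\sc E.~Bru\`e, M.~Colombo} and {\sc A.~Kumar} \cite{BCK}, see also \cite{CCK}. For compressible fluids, positive definite stresses are used in \cite{CVY,HZ}, the density corrector in \cite{LQZZ}, and divergence-free positive majorants of the errors in \cite{HZ}. The constraints on such tensors were found by {\sc D.~Serre} \cite{Se}.

\section{Sketch of the method}\label{sec:sketch}

This section is heuristic and is not used in the proofs.

We keep the error in the form $\partial_tm+\dv(F+R)=0$ with $R$ positive definite. A droplet of mass $\mm$ and radius $r$, moving with velocity $V$, carries the stress $\mm V\otimes V$. It dissipates energy at the rate $r|V|^2$, because a ball has capacity of order $r$. Dense droplets therefore carry stress cheaply.

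Suppose that $R$ varies at scale $\ell$ and has size $\ell$ in $L^1$. We replace it by $\ell^{-3}$ flights per unit time, each of length $\ell$ and momentum $\ell^3$. The energy stays bounded if $|V|\le\ell^{-3}$, and this gives $\mm=\ell^6$. The total dissipation is then $r\ell^{-5}$. So we need $r\ll\ell^5$, and the density is at least $\ell^{-9}$.

The droplet has to be accelerated, with a force $\ell^{-1}$. It also has to be confined against its own pressure, with a force $\rho^\gamma r^2=\ell^{10-9\gamma}$. Both forces are transmitted by a new positive stress, which lives at scales much smaller than $\ell$. The iteration closes if confinement costs less than acceleration. This is the condition $\gamma<11/9$.

The new stress involves all the scales between $\ell^5$ and $\ell$, but its fine parts occupy very little space. A scheme with one frequency per step would lose this information. We write $R$ as a sum of {\em packets}, each with its own scale, moving centre and clock, and we refine each packet separately.

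\section{Technical lemmas}\label{sec:lemmas}

\subsection{Parameters and weights}

Fix $0<\eps\le1/100$ with
\begin{equation}\label{gamma}
9(\gamma-1)+5\eps\le2,
\end{equation}
and set
\[
\alpha=\frac\eps{10},\qquad q=\frac\eps{100},\qquad \kappa=\frac q{100},\qquad \eta=\frac{\kappa\eps}{100},\qquad M=\lceil2/\kappa\rceil .
\]
An integer $N\ge3$ will be fixed in Section \ref{sec:sweep}. To a dyadic scale $\ell=2^{-k}$ we attach
\[
s=2^{-\lceil(1+\kappa)k\rceil},\qquad K=\ell/s\in[\ell^{-\kappa},2\ell^{-\kappa}],\qquad L=|\log\ell|^N,
\]
\[
\delta=sK^{\eps/2},\qquad \delta_1=sK^{\eps/4}.
\]
The constants in $\lesssim$ and $\approx$ depend only on $\gamma$ and $B$, and {\em not on $N$}. We write $f\la g$ for $f\le|\log\ell|^Cg$ with $C=C(\gamma,B,N)$. All scales are at most $\ell_0$, which is taken small in terms of $\gamma,B,N$. In particular any fixed positive power of $K$ absorbs the factor in $\la$.

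Spatial derivatives are measured pointwise by
\[
[f]_{\lambda,k}=\sum_{|\beta|\le k}\lambda^{|\beta|}|\partial_x^\beta f| .
\]
Let $|x|$ be the distance to $0$ in $\T^3$, let $\langle y\rangle=(1+|y|^2)^{1/2}$, and put
\[
\omega_\lambda(x)=\sum_{k\in\Z^3}e^{-\langle(x-k)/\lambda\rangle}.
\]
For small $\lambda$ we have
\[
\tfrac13e^{-|x|/\lambda}\le\omega_\lambda\le\min(1,9e^{-|x|/\lambda}),\qquad
|\nabla\log\omega_\lambda|\le1/\lambda,\qquad [\omega_\lambda]_{\lambda,M+3}\lesssim\omega_\lambda .
\]
Finally $\chi$ is a smooth radial non-increasing function, equal to $1$ on $\{|y|\le1/2\}$ and supported in $\{|y|<1\}$.

\subsection{Five lemmas}

\begin{lemma}\label{lem:split}
Let $s$ be dyadic and let $b>0$ on $\T^3$ satisfy $|\nabla\log b|\le1/(2s)$. For $y\in s\Z^3/\Z^3$ set
\[
\pi^b_y(x)=\frac{b(y)\,\omega_s(x-y)}{\sum_{y'}b(y')\,\omega_s(x-y')} .
\]
The denominator is $\approx b(x)$, and this remains true for a translated lattice. Moreover
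\[
\sum_y\pi_y^b=1,\qquad b(x)\pi^b_y(x)\approx b(y)\,\omega_s(x-y),\qquad [\pi^b_y]_{s,M+3}\lesssim\pi^b_y .
\]
\end{lemma}

\begin{proof}
The ratio $b(y')/b(x)$ lies between $e^{\pm|x-y'|/(2s)}$, so the sum is comparable to its nearest term. The rest follows from $[\omega_s]_{s,M+3}\lesssim\omega_s$.
\end{proof}

\begin{lemma}\label{lem:nash}
Let $\mathcal K$ be the cone of symmetric matrices $G$ with $G\ge\frac\eta{20}(\tr G)\Id\ge0$. There are finitely many nonzero $\xi_i\in\Z^3$, including the coordinate vectors, and Lipschitz functions $c_i\ge0$ on $\mathcal K$ with $c_i(0)=0$, such that $G=\sum_ic_i(G)\,\xi_i\otimes\xi_i$.
\end{lemma}

\begin{proof}
Rational directions are dense. Hence a positive definite matrix is interior to the cone spanned by finitely many $\xi\otimes\xi$ with $\xi\in\Z^3$. Near it the coefficients can be chosen affine and positive. Use a partition of unity on the compact set $\mathcal K\cap\{\tr G=1\}$ and extend by homogeneity.
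\end{proof}

Let $(I_n)_{n\in\Z}$ be consecutive intervals covering $\R$, with midpoints $t_n$. We write $\Pi_nG$ for the time integral of $G$ against the continuous function that equals $1$ at $t_n$, vanishes at the other $t_j$, and is affine in between.

\begin{lemma}\label{lem:time}
Let $G$ be a locally bounded function of time.
\begin{itemize}
\item[a)] $G-\sum_n(\Pi_nG)\,\delta_{t=t_n}=W''$, where on $J=[t_n,t_{n+1}]$ we have $|W'|\le\int_J|G|$ and $|W|\le|J|\int_J|G|$.
\item[b)] If $\int_{I_n}(t-t_n)G\,dt=0$ for all $n$, then $G-\sum_n(\int_{I_n}G)\,\delta_{t=t_n}=W''$, with the same bounds on $J=I_n$.
\end{itemize}
In both cases $W$ depends linearly on $G$.
\end{lemma}

\begin{proof}
For a), solve $W''=G$ on each $[t_n,t_{n+1}]$ with zero boundary values. The jump of $W'$ at $t_n$ is $-\Pi_nG$. For b), integrate $G$ twice from each end of $I_n$ with zero data. The two values at $t_n$ agree by the moment condition, and $W'$ jumps by $-\int_{I_n}G$.
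\end{proof}

\begin{lemma}\label{lem:antidiv}
Let $g$ be smooth and even, with integral zero and support in $(-2\lambda,2\lambda)^3$, and let $v\in\R^3$. There is a symmetric field $Z$, bilinear in $(g,v)$ and supported in the same cube, with $\dv Z=gv$ and $[Z]_{\lambda,M}\lesssim\lambda|v|\sup\,[g]_{\lambda,M+1}$.
\end{lemma}

\begin{proof}
By scaling take $\lambda=1$. Integrating in one variable after the other, one writes a function of integral zero as the divergence of a field supported in the same cube, with no loss in $C^k$. The first moments of $g$ vanish, so this can be done twice. Thus $g=\dv\dv G$, and we may symmetrize $G$. With $b=\dv G$, take $Z=v\otimes b+b\otimes v-(v\cdot\nabla)G$.
\end{proof}

The last lemma gives a positive stress that transmits a force across many scales with almost no loss.

\begin{lemma}\label{lem:chain}
Let $\lambda_0<s$ be dyadic. There are smooth symmetric fields $Q$ and $\Psi_\lambda$ on $\T^3$, for dyadic $\lambda\in[\lambda_0,s]$, such that $\dv\sum_\lambda\Psi_\lambda=\dv Q$ and
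\[
\Psi_\lambda\ge\frac\eta{12}(\tr\Psi_\lambda)\Id,\qquad
[\Psi_\lambda]_{\lambda,M}\lesssim\tr\Psi_\lambda\approx\lambda^{\eta-2}\omega_\lambda,\qquad
[Q]_{s,M+3}\lesssim s^{\eta-2}\omega_s .
\]
\end{lemma}

\begin{proof}
We work on $\R^3$ and periodize at the end. The field $\mathcal A\Phi=(\Delta\Phi)\Id-\nabla^2\Phi$ is divergence free for every $\Phi$. Let $\varrho=(\lambda_0^2+|x|^2)^{1/2}$. The eigenvalues of $\mathcal A(\varrho^\eta)$ are
\[
2\eta\varrho^{\eta-2}\qquad\text{and, twice,}\qquad\eta\varrho^{\eta-2}\big(2-(2-\eta)|x|^2/\varrho^2\big).
\]
They lie between $\eta^2\varrho^{\eta-2}$ and $2\eta\varrho^{\eta-2}$. Put $e_\lambda=c\lambda^{\eta-2}\exp(-\langle x/\lambda\rangle)$, with $c$ so small that $e=\sum_\lambda e_\lambda\le\frac12\eta^2\varrho^{\eta-2}$. Put $\chi_{\lambda_0}=\chi(x/\lambda_0)$, and $\chi_\lambda=\chi(x/\lambda)-\chi(2x/\lambda)$ for $\lambda>\lambda_0$. On the support of $\chi_\lambda$ we have $\varrho\approx\lambda$. Therefore
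\[
\Psi_\lambda=\chi_\lambda\big(\mathcal A(\varrho^\eta)-e\,\Id\big)+e_\lambda\Id
\]
has the stated properties. The field $Q=\sum_\lambda\Psi_\lambda-\mathcal A(\chi(x/s)\varrho^\eta)$ vanishes for $|x|\le s/2$ and equals $e\,\Id$ for $|x|\ge s$. Its bound follows.
\end{proof}

\section{Packets and their refinement}\label{sec:packets}

\subsection{Definition and statement}

\begin{defi}
A {\em packet} consists of a dyadic scale $\ell\le\ell_0$, an amplitude $A\in(0,1]$, a clock $h(t)>0$, a centre $Y(t)\in\T^3$ and a symmetric stress $R(t,x)$, measurable in $t$ and $C^M$ in $x$. With
\[
a(t,x)=A\ell\,\omega_\ell(x-Y(t)),
\]
we require the following on $\R\times\T^3$.
\begin{itemize}
\item[\rm(P1)] $|(1/h)'|\le1$, \ $\ell^{-3}\le h\le\ell^{-4+\alpha}$, \ $\int_t^{t+1}h\le\ell^{-3-\eps}$, \ and $|Y'|\le\ell h$.
\item[\rm(P2)] $L^{-1}ah\le\tr R\le Lah$.
\item[\rm(P3)] $|\partial_x^\beta R|\le(L/\ell)^{|\beta|}\tr R$ for $1\le|\beta|\le M$.
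\item[\rm(P4)] $R\ge\big(\frac\eta{20}+|\log\ell|^{-1}\big)(\tr R)\Id$.
\end{itemize}
The packet is {\em active} if $A\ell>\delta$. Its {\em weight} is $A^q\ell^{2q}$.
\end{defi}

An active packet has $A\ge1/K$. A {\em piece} will be a pair (density, momentum) that solves the continuity equation, is Lipschitz in time and is smooth in space.

\begin{prop}\label{prop:step}
To a packet and a point $o\in\T^3$ one can associate the following objects.

\smallskip\noindent{\rm i)} A {\em smooth piece} $(\sigma,w)$ with
\begin{equation}\label{smooth}
[w]_{s,M+1}\la a/s,\qquad [\sigma]_{s,M+1}\la\ell^3a/s^2 .
\end{equation}

\noindent{\rm ii)} If the packet is active, a second piece $(\rho_d,\rho_dv)$, the {\em droplet}. Here $\rho_d\ge0$ has mass $\mm\in[\ell^6,\ell^{6-\alpha}]$ and is supported in a ball of centre $X(t)$ and radius $r(t)=\ell^{1+2\eps}/f(t)$. The centre stays on the network $\Gamma=o+\bigcup_is(\Z^3+\R\xi_i)$, and
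\begin{equation}\label{drop1}
s^{-3}\le f\le\ell^{-4},\qquad\int_t^{t+1}f\le K^4\ell^{-3-\eps},\qquad \ell^6\le r\le\ell^4 .
\end{equation}
On the ball,
\begin{equation}\label{drop2}
\rho_d\le\ell^{-9-7\eps},\quad[\rho_d]_{r,M+1}\la\min(\rho_d+\ell,\ \mm r^{-3}),\quad[v]_{r,M+1}\lesssim sf,\quad\int\rho_d|v|^2dx\le\ell^{\alpha/2}.
\end{equation}
If the packet is not active, $\rho_d=0$.

\smallskip\noindent{\rm iii)} Finitely many packets of scale at most $s$, the {\em children}, whose stresses $R'$ satisfy
\begin{equation}\label{identity}
\partial_t(w+\rho_dv)+\dv\Big(\rho_dv\otimes v+\sum R'\Big)=\dv R .
\end{equation}
Their scales and amplitudes depend only on $(\ell,A)$. Their total weight is at most half the weight of the parent. An active packet has an active child.

\smallskip\noindent{\rm iv)} The children remain packets after the following two changes of their stresses.
\begin{itemize}
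\item[a)] A symmetric field $E_1$ with $[E_1]_{s,M}\le Ka/s^2$ is divided among certain children of scale $s$, and subtracted.
\item[b)] A symmetric field $E_2$ supported in the ball of the droplet, with $[E_2]_{r,M}\le K^{\eps/32}s^3f/r^2$, is subtracted at each time $t$ from a certain child whose scale lies in $[r(t),2r(t))$.
\end{itemize}
\end{prop}

The proof takes up the rest of this section. All arbitrary choices, such as nearest points, paths and trees, are made by fixed rules. For an inactive packet Sections \ref{sec:path}--\ref{sec:droplet} are skipped, and the terms defined there are zero.

\subsection{Time slots and the stress to be carried}

Cut $\R$ into consecutive {\em slots} $I_n$ with $\int_{I_n}h=1$, where $I_0$ starts at $t_*$. Then $\ell^{4-\alpha}\le|I_n|\le\ell^3$, and a unit interval meets $\lesssim\ell^{-3-\eps}$ slots. Let $t_n$ be the midpoints and put
\[
a_n=a(t_n,\cdot),\qquad b_n=\min(a_n,\delta).
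\]
By (P1), during a slot $\log h$ varies by at most $1$ and $Y$ moves by at most $\ell$. So $h\approx1/|I_n|$ and $a\approx a_n$ on $I_{n-1}\cup I_n\cup I_{n+1}$.

Let $R_s$ be the convolution of $R$ in $x$, at scale $s$, with a fixed kernel in $C_c^\infty$ of integral one whose moments of order $1,\dots,M-1$ vanish. By (P3), $\tr R$ is almost constant on balls of radius $O(s)$, and
\begin{equation}\label{moll}
[R_s-R]_{s,M}\lesssim(L/K)^M\tr R\le\ell\,\tr R .
\end{equation}
Set $\tilde R=(1-\sqrt\ell)R_s$ and $H_n=\Pi_n\tilde R$. Then $[\tilde R]_{s,M+3}\lesssim\tr R$, and
\begin{equation}\label{Hn}
L^{-1}a_n\lesssim\tr H_n\lesssim La_n,\qquad s^{|\beta|}|\partial^\beta H_n|\lesssim\frac LK\tr H_n\quad(1\le|\beta|\le M+3).
\end{equation}
Also $H_n$ satisfies (P4) with the constant lowered by $O(\ell)$.

Fix a smooth $\Theta:[0,\infty)\to(0,1]$ with $\Theta=1$ on $[0,1]$ and $\Theta(z)=1/z$ for $z\ge2$. Put
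\[
\Theta_n=\Theta(a_n/\delta),\qquad G_n=(1-\Theta_n)H_n .
\]
Then $\Theta_na_n\approx b_n$. The field $G_n$ is the part that the droplet will carry. It takes values in $\mathcal K$, vanishes where $a_n\le\delta$, and satisfies
\begin{equation}\label{Gn}
|G_n|\lesssim La_n,\qquad s^{|\beta|}|\partial^\beta G_n|\lesssim L^2s\quad(1\le|\beta|\le M+3).
\end{equation}
For an inactive packet $G_n=0$.

\subsection{The path of the droplet}\label{sec:path}

Let $\mathcal B_n$ be the ball of centre $Y(t_n)$ and radius $\ell(10+\log(A\ell/\delta))$. On $\mathcal B_n$ we have $a_n\gtrsim\delta$. The field $G_n$ vanishes outside $\mathcal B_n$ and within distance $\ell$ of its boundary. The points of $o+s\Z^3$ are called {\em nodes}, and the segments from a node $x_0$ to $x_0+s\xi_i$ are called {\em edges}. The number of nodes in $\mathcal B_n$ is between $K^3$ and $CK^3L$. Set
\[
\tau=\ell^{4-\alpha}K^{-3}L^{-2},\qquad \mm=\delta_1s\tau\in[\ell^6,\ell^{6-\alpha}].
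\]

The path is a sequence of {\em steps}, each along one edge. We write $X=x_0+sy\xi_i$ with $y\in[0,1]$. There are two kinds of motion.
\begin{itemize}
\item A {\em slow step} follows a coordinate edge from rest to rest in a time $d\ge\tau$. The coordinate $y$ is a fixed smooth monotone profile rescaled to that time.
\item A {\em run} follows a chord, that is, a maximal chain of at least three edges of direction $\xi_i$ in $\mathcal B_n$. On the interior edges
\[
|\dot y|=\frac s\mm\Big(\delta_1+\frac14c_i(G_n(X))\Big).
\]
On the two end edges the acceleration is constant, between rest and $|\dot y|=1/\tau$. The speeds match because $G_n=0$ there.
\end{itemize}

Let $O_n$ be the node nearest to $Y(t_n)$. Let $O_n^-$ be the node nearest to $Y(\inf I_n)+3\ell(1,0,0)$. During $I_n$ the droplet does four things.
\begin{enumerate}
\item It goes from $O_n^-$ to $O_n$ along a shortest coordinate path, by equal slow steps, in total time $|I_n|/K^2$.
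\item It makes a closed tour, by equal slow steps, around a spanning tree of the nodes of $\mathcal B_n$ made of coordinate edges. When it first reaches the initial node of a chord, it runs along that chord and back. The tour ends at time $t_n$.
\item It performs the time reversal of this tour.
\item It goes from $O_n$ to $O_{n+1}^-$ as in the first stage.
\end{enumerate}

The runs take a total time $\lesssim K^3L\tau\ll|I_n|$, and stages 1 and 4 have $\approx K$ steps. So every slow step has a duration $d$ with $\tau\le d\lesssim s^3$. A step of a run has $d\le2\tau$ and $1/d\lesssim LK^{1-\eps/4}/\tau$. Along an interior edge the speed varies by a factor $1+O(L^2s/\delta_1)$. The path is $C^{1,1}$. Each chord is run four times, symmetrically about $t_n$. Finally,
\begin{equation}\label{mult}
\text{in one slot each node is an endpoint of a bounded number of steps.}
\end{equation}

On a step of duration $d$ put $f_0=1/d+K^{\eps/4}/\max(d,\tau)$. Then
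\begin{equation}\label{kin}
|\dot X|\lesssim sf_0,\qquad\mm|\dot X|\lesssim Ls^2a_n(X),\qquad\mm|\ddot X|\lesssim L^2s^3f_0 .
\end{equation}
The first two bounds are immediate. For the third, on slow steps and end edges we have $\mm|\ddot X|\lesssim\mm s/d^2\le s^3K^{\eps/4}/d$. On interior edges, \eqref{Gn} gives $\mm|\ddot X|\lesssim L^2s^3|\dot y|$.

We now regularize $f_0$. Define $f_1$ and $f$ by
\[
\frac1{f_1(t)}=\inf_{t'}\Big(\frac1{f_0(t')}+|t-t'|\Big),\qquad
f(t)=\int f_1(t')^2\,\chi\big(2f_1(t')(t-t')\big)\,dt' .
\]
The function $1/f_1$ is $1$-Lipschitz. Hence $f\approx f_1\ge f_0$, $|f'|\lesssim f^2$ and $|f''|\lesssim f^3$. On a step, $f_1$ is at most $f_0$ plus the minimum of $\sup f_0$ and the inverse distance to the endpoints of the step. Its integral over the step is thus $\lesssim K^{\eps/4}+|\log\ell|$. We obtain
\begin{equation}\label{f}
K^{\eps/4}s^{-3}\lesssim f\la K^{4-\eps/4}\ell^{-4+\alpha},\qquad
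\int_{\rm step}f\lesssim K^{\eps/4},\qquad
\int_t^{t+1}f\la K^{3+\eps/4}\ell^{-3-\eps}.
\end{equation}
With $r=\ell^{1+2\eps}/f$ this gives \eqref{drop1}, and also $r\ge\ell^{5+2\eps}$, $|\dot r|\lesssim\ell$ and $|\ddot r|\lesssim\ell f$.

\subsection{The stress carried by the droplet}

Fix an even smooth $\psi\ge0$, supported in $[-1,1]^3$, with $\sum_{z\in\Z^3}\psi(\cdot-z)=1$. Put $\psi_\lambda=\lambda^{-3}\psi(\cdot/\lambda)$ and
\[
\cT=\mm\,\psi_s(x-X)\,\dot X\otimes\dot X=\cT^{\rm run}+\cT^{\rm slow},
\]
split according to the kind of motion. The time integral of $\cT$ over one step is
\[
\Big(\int_0^1\frac{\mm|\dot y|}s\;\psi\Big(\frac{x-x_0}s-y\xi_i\Big)\,dy\Big)\,\xi_i\otimes\xi_i .
\]
For a slow step, $\mm|\dot y|/s\lesssim\delta_1$. On any edge of direction $\xi_i$, the sum of $\mm|\dot y|/s$ over the runs of the slot is $c_i(G_n)+O(\delta_1)$. By \eqref{Gn}, $c_i(G_n)$ varies by less than $\delta_1$ over distances $O(s)$. The functions $\psi((x-x_0)/s-y\xi_i)$ add up to $1$ when $x_0$ ranges over the nodes. Near a given point we may therefore subtract the value of $c_i(G_n)$ at that point before differentiating. All these fields vanish except where $b_n\approx\delta$. Using \eqref{mult} we conclude that
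\begin{equation}\label{T}
\Big[\int_{I_n}\cT^{\rm run}dt-G_n\Big]_{s,M+3}+\int_{I_n}[\cT^{\rm slow}]_{s,M+3}\,dt\lesssim K^{-\eps/4}b_n,
\qquad\int_{I_n}[\cT]_{s,M+3}\,dt\lesssim La_n .
\end{equation}

\subsection{The droplet and its confining children}\label{sec:droplet}

Let $\varphi(y)=c\,\chi(y)\exp(-100|\log\ell|\,|y|^2)$ have integral one, so that $c\la1$. Define
\[
\rho_d=\frac\mm{r^3}\,\varphi\Big(\frac{x-X}r\Big),\qquad v=\dot X+\frac{\dot r}r(x-X).
\]
This pair solves the continuity equation, and $\rho_d\la\ell^{-9-6\eps-\alpha}$. Where $\chi\ne1$ the exponential is at most $\ell^{25}$, which gives the bound on $[\rho_d]_{r,M+1}$. By \eqref{kin} and \eqref{f}, $\mm|\dot X|^2\la s^3\ell f\la K\ell^\alpha$. This proves \eqref{drop2}.

A direct computation gives
\[
\partial_t\big(\rho_dv-\mm\psi_s(x-X)\dot X\big)+\dv(\rho_dv\otimes v-\cT)
=\big(\rho_d-\mm\psi_s(x-X)\big)\ddot X+\rho_d\frac{\ddot r}r(x-X).
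\]
Let $\lambda(t)$ be the dyadic number in $[r,2r)$, and write
\[
r^{-3}\varphi(\cdot/r)-\psi_s=\big(r^{-3}\varphi(\cdot/r)-\psi_{\lambda(t)}\big)+\sum_{\lambda(t)<\lambda\le s}(\psi_{\lambda/2}-\psi_\lambda).
\]
Apply Lemma \ref{lem:antidiv} to each difference, with the vector $\mm\ddot X$. The term with $\ddot r$ is the gradient of a function supported in the ball, since $\varphi$ is radial. Its coefficient satisfies $\mm|\ddot r|\le s^3f$. With $\lambda_0=\ell^6$ we get
\begin{equation}\label{Z}
\partial_t\big(\rho_dv-\mm\psi_s(x-X)\dot X\big)+\dv(\rho_dv\otimes v)=\dv\Big(\cT+\sum_{\lambda_0\le\lambda\le s}Z_\lambda\Big).
\end{equation}
Here $Z_\lambda$ is symmetric, it is supported in $\{|x-X|\lesssim\lambda\}$, and $[Z_\lambda]_{\lambda,M}\la s^3f/\lambda^2$.

Take $\Psi_\lambda$ and $Q$ from Lemma \ref{lem:chain}, and put $g=K^{\eps/16}\lambda_0^{-\eta}s^3f$. Since $(s/\lambda_0)^\eta\le K^{\eps/16}$,
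\begin{equation}\label{g}
K^{\eps/16}s^3f\le g\lambda^\eta\le K^{\eps/8}s^3f\qquad(\lambda_0\le\lambda\le s).
\end{equation}
For each dyadic $\lambda\in[\lambda_0,s]$ we define a {\em confining child}. It has scale $\lambda$, amplitude $1$ and centre $X$. Its clock and stress are
\[
h_\lambda=g\lambda^{\eta-3},\qquad R'=g\,\Psi_\lambda(x-X)-Z_\lambda .
\]

The clock is a large constant multiple of $f$. By \eqref{kin}, \eqref{f} and \eqref{g} we have $|(1/h_\lambda)'|\le1$, $h_\lambda\ge\lambda^{-3}$ and $|\dot X|\le\lambda h_\lambda$. Moreover
\[
h_\lambda\la K^{\alpha-\eps/8}\,\lambda^{-3}s^{-1+\alpha},\qquad
\int_t^{t+1}h_\lambda\la K^{-5\eps/8}\,\lambda^{-3}s^{-\eps}.
\]
As $\alpha<\eps/8$ and $\lambda\le s$, this proves (P1).

Next, $\tr(g\Psi_\lambda)\approx\lambda h_\lambda\omega_\lambda$. On the support of $Z_\lambda$ this trace is $\gtrsim K^{\eps/16}s^3f/\lambda^2$. So $Z_\lambda$ is a perturbation of relative size $\la K^{-\eps/16}$, together with its derivatives at scale $\lambda$. The same holds for $E_2$ when $\lambda=\lambda(t)$, with $K^{-\eps/32}$. Lemma \ref{lem:chain} now gives (P2)--(P4), and also part iv b). These children are active.

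Finally $gs^{\eta-2}\le K^{\eps/8}sf$, and its integral over one step is $\lesssim K^{-\eps/8}\delta$. The nodes visited during $I_n$ have $b_n\approx\delta$. By \eqref{mult} and Lemma \ref{lem:split},
\begin{equation}\label{Q}
\int_{I_n}[g\,Q(x-X)]_{s,M+3}\,dt\lesssim K^{-\eps/8}\,b_n .
\end{equation}

\subsection{The sweeping children}\label{sec:sweep}

What is left of $H_n$ is
\begin{equation}\label{Dn}
D_n=H_n-\int_{I_n}\cT^{\rm run}dt-\Pi_n\big(\cT^{\rm slow}+g\,Q(x-X)\big).
\end{equation}
By \eqref{T} and \eqref{Q}, $[D_n-\Theta_nH_n]_{s,M+3}\lesssim K^{-\eps/8}b_n$. With \eqref{Hn} this gives
\begin{equation}\label{Dn2}
L^{-1}b_n\lesssim\tr D_n\lesssim Lb_n,\qquad[D_n]_{s,M+3}\lesssim\tr D_n .
\end{equation}
The relative errors so far are $\la K^{-\eps/8}$, whereas $|\log\ell|^{-1}-|\log s|^{-1}\gtrsim|\log\ell|^{-1}$. Hence $D_n$ satisfies (P4) at scale $s$.

We distribute $D_n$ among children that visit the cells of size $s$ one after the other. Let $y_n\in s\Z^3$ be nearest to $Y(t_n)$. Fix a path by adjacent points through the $K^3$ points of $s\Z^3\cap[0,\ell)^3$, starting at $0$. There is one {\em sweeping child} for each $z\in\ell\Z^3/\Z^3$. During $I_n$ it follows the translate of this path by $y_n+z$ forth, back, forth and back. It then goes to $y_{n+1}+z$ by a shortest lattice path, the same for all $z$ up to translation. It spends the same time $d_n\approx|I_n|/K^3$ at each position.

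Every $y\in s\Z^3/\Z^3$ receives a bounded number of visits during $I_n$. One of them is before $t_n-|I_n|/5$ and another is after $t_n+|I_n|/5$. Let $\tau_j$ be the middle times of these visits. Start from equal weights, increase the weight of one of these two visits, and normalize. This yields $p_j\approx1$ with
\[
\sum_jp_j=1,\qquad\sum_jp_j(\tau_j-t_n)=0 .
\]
During visit $j$, the visiting child is given the stress
\[
R'=\frac{p_j}{d_n}\,\pi^{b_n}_y\,D_n .
\]
The total stress $R^{\rm sw}$ of the sweeping children then satisfies
\begin{equation}\label{sw}
\int_{I_n}R^{\rm sw}dt=D_n,\qquad\int_{I_n}(t-t_n)R^{\rm sw}dt=0,\qquad\int_{I_n}[R^{\rm sw}]_{s,M+3}\,dt\lesssim La_n .
\end{equation}

The child $z$ has scale $s$, clock $h'=K^{3+\eps/2}h$ and amplitude $A'=\min(1,A\ell\,\omega_\ell(z)/\delta)$. Its centre interpolates its positions linearly. Property (P1) is immediate. At a visited point $b_n(y)\approx A'\delta$, and $\delta/d_n\approx sh'$. So Lemma \ref{lem:split} and \eqref{Dn2} give (P3) and (P4). They also give (P2) with a constant $CL$, where $C$ does not depend on $N$.

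Since $|\log s|^N\ge(1+\kappa)^NL$, it is enough to have $(1+\kappa)^N\ge C$. We fix $N$ so that this holds, both for this constant and for the similar constant in the next subsection.

\subsection{The remainder and the smooth piece}

There is one {\em remainder child} for each $y\in s\Z^3/\Z^3$. It has scale $s$, centre $Y+y$, clock $K^3h$, amplitude $\sqrt\ell\,K^{-2}A\,\omega_\ell(y)$, and stress
\[
R'=\pi_y^{\omega_\ell}(x-Y)\,(R-\tilde R).
\]
For part iv a) we replace $R-\tilde R$ by $R-\tilde R-E_1$. By \eqref{moll} and $\tr R\ge L^{-1}\ell^{-3}a$,
\[
[R-\tilde R-E_1-\sqrt\ell\,R]_{s,M}\la K^3\ell\,\tr R .
\]
This is a relative error at most $\ell^{1/4}$. Properties (P1)--(P4) follow as for the sweeping children, with or without $E_1$.

Apply Lemma \ref{lem:time} a) to $\tilde R-\cT^{\rm slow}-gQ(x-X)$. Apply part b) to $\cT^{\rm run}+R^{\rm sw}$, which is allowed by \eqref{sw} and the symmetry of the runs. By \eqref{Dn} the Dirac masses cancel in the difference. Hence
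\begin{equation}\label{W}
\tilde R-\cT-g\,Q(x-X)-R^{\rm sw}=\partial_t^2W,\qquad[\partial_tW]_{s,M+3}\la a,\qquad[W]_{s,M+3}\la\ell^3a .
\end{equation}
Define
\[
\sigma=-\dv\dv W-\mm\psi_s(x-X),\qquad w=\dv\partial_tW-\mm\psi_s(x-X)\dot X .
\]
This pair solves the continuity equation. The bounds \eqref{smooth} follow from \eqref{W}, \eqref{kin} and $\mm s^{-3}=\delta_1\tau/s^2$. Adding \eqref{Z}, the divergence of \eqref{W}, and the divergences of the stresses of the three kinds of children gives \eqref{identity}.

It remains to add up the weights. Relative to $A^q\ell^{2q}$, the contributions are as follows.
\begin{itemize}
\item The sweeping children give $\lesssim K^{-q}$, because $A'\le AK\omega_\ell(z)$.
\item The confining children give $\lesssim K^{-q}$, because $A\ge1/K$.
\item The remainder children give $\lesssim K^3\ell^{q/2}$.
\end{itemize}
The total is at most $1/2$. This proves Proposition \ref{prop:step}.\qed

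\section{Proof of Theorem \ref{thm:shadow}}\label{sec:proof1}

\subsection{The tree and the networks}

Let $\ell_0$ be dyadic with $\zeta^{q/3}\le\ell_0<2\zeta^{q/3}$. The stress $R_0=10\zeta\,\Id-\bar E$ satisfies
\begin{equation}\label{root}
\partial_t\bar m+\dv\big(F(\bar\rho,\bar m)+R_0\big)=0 .
\end{equation}
Split $R_0$ by Lemma \ref{lem:split}, with $b=1$ and lattice spacing $\ell_0$. This gives $\ell_0^{-3}$ packets of scale $\ell_0$, with fixed centres, clock $\ell_0^{-3}$ and amplitude $\zeta\ell_0^2$. Their total weight is at most $1$.

By Proposition \ref{prop:step} iii), the scales and amplitudes of all descendants are known in advance. Only finitely many have a given scale. We enumerate them by non-increasing scale. The total weight is at most $2$, so
\begin{equation}\label{count}
\sum_{\rm all}A\ell^{2q}\le2,\qquad\sum_{\rm active}\ell^{3q}\le2 .
\end{equation}

Next we choose the points $o$ of the active packets, in this order. Consider one of scale $\ell$, and an earlier one of scale $\ell'\le\ell^{1/3}$ with point $o'$. The spacing $s'$ is a multiple of $s$. If the two networks come within $2\ell^{4/3}$ of each other, then $o-o'$ is within that distance of $\bigcup_{i,j}s(\Z^3+\R\xi_i+\R\xi_j)$. Modulo $s\Z^3$ this set is a finite union of rational planes and lines. So a proportion $\lesssim\ell^{4/3}/s$ of the points $o$ is excluded. There are at most $2\ell^{-3q}$ earlier active packets, so some $o$ remains. We have arranged that
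\begin{equation}\label{sep}
\operatorname{dist}(\Gamma,\Gamma')>\ell^4+\ell'^4\quad\text{for distinct active packets with }\ell^3\le\ell'\le\ell^{1/3}.
\end{equation}
In particular the droplets of two such packets never meet.

\subsection{The nonlinear errors}

The {\em radius} of a piece at time $t$ is $s$ for a smooth piece and $r(t)$ for a droplet. It always lies in $[\ell^6,\ell/2]$.

\begin{lemma}\label{lem:nonlinear}
Fix a time and a piece of a packet of the tree. Let $(\rho,m)$ be the sum of $(\bar\rho,\bar m)$ and of any set of other pieces whose radii are at least as large, and let $u=m/\rho$. Denote by $\Delta$ the increment caused by adding the given piece. Then $\rho\ge\bar\rho-\ell_0$ before and after the addition, and the following hold.
\begin{itemize}
\item[a)] For a smooth piece, $[\Delta F]_{s,M}\la a/s^2$.
\item[b)] For a droplet, $\Delta F-\rho_dv\otimes v$ is supported in its ball, and $[\Delta F-\rho_dv\otimes v]_{r,M}\la s^3f/r^2$.
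\item[c)] In both cases
\[
\|\Delta\rho\|_{L^\gamma}+\|\Delta m\|_{L^1}+\|\Delta(\rho u\otimes u)\|_{L^1}\le A\ell^{3q},\qquad\|\Delta u\|_{H^1}\le A\ell^{3q}\,k(t),
\]
where $k$ depends only on the piece and $\int_t^{t+1}k^2\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
{\it First step: the background.} Let $\lambda\ge\ell^6$ be the radius of the given piece. Primes refer to other packets. By \eqref{smooth} and \eqref{count}, the smooth pieces of radius at least $\lambda$ satisfy
\[
\sum[\sigma']_{\lambda,M+1}\le\sum A'\ell'^{3/2}\le\ell_0,\qquad
\sum[w']_{\lambda,M+1}\le\sum A'\ell'^{-q}\le2\lambda^{-3q}\le1/\ell .
\]
Droplets have nonnegative density, so the lower bound on $\rho$ follows.

A droplet of radius at least $\lambda$ has $\ell'\ge\lambda^{1/4}$. If the given piece is smooth, this implies $\ell'\ge\ell^{1/3}$. If it is a droplet, it implies $\ell'\ge\ell^3$, and then by \eqref{sep} only droplets with $\ell'>\ell^{1/3}$ can meet it. In both cases the relevant droplets have speed $\lesssim\ell'^{-3}\le1/\ell$. By \eqref{drop2} and \eqref{count}, on the support of the given piece,
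\begin{equation}\label{background}
\frac1{2B}\le\rho\le\ell^{-4},\qquad[\rho]_{\lambda,M+1}\la\rho,\qquad[m]_{\lambda,M+1}\la\rho/\ell,\qquad[u]_{\lambda,M+1}\la1/\ell .
\end{equation}

{\it Second step: a smooth piece.} Put $z=w-\sigma u$, so that $[z]_{s,M+1}\la a/s\le K$. We have
\[
\Delta u=\frac z{\rho+\sigma},\qquad
\Delta(\rho u\otimes u)=\sigma\,u\otimes u+u\otimes z+z\otimes u+\frac{z\otimes z}{\rho+\sigma},
\]
and $\Delta P=\sigma\int_0^1P'(\rho+y\sigma)\,dy$. Use \eqref{hypP}, \eqref{smooth}, \eqref{background} and $\rho^{\gamma-1}\le1/\ell$. Each of $\nabla\Delta u$, $\Delta(\rho u\otimes u)$ and $\Delta P$ has $[\,\cdot\,]_{s,M}\la a/s^2$. This proves a). Since $\|a\|_{L^p}\lesssim A\ell^{1+3/p}$, all the norms in c) are $\la AK^2\ell^{1/2}$.

{\it Third step: a droplet.} Put $\phi=\rho_d/(\rho+\rho_d)$. By \eqref{drop2} and \eqref{background}, $[\phi]_{r,M+1}\la1$ and $[v-u]_{r,M+1}\la sf$. We have $\Delta u=\phi(v-u)$ and
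\[
\Delta F-\rho_dv\otimes v=-\rho\phi\,(v-u)\otimes(v-u)-\cS(\nabla\Delta u)+\Big(\rho_d\int_0^1P'(\rho+y\rho_d)\,dy\Big)\Id .
\]
Recall that $fr=\ell^{1+2\eps}$ and $s^3f\ge1$. For the first two terms, $r^2[\,\cdot\,]_{r,M}$ is respectively
\[
\la\ell^{-4}(sfr)^2\le1\qquad\text{and}\qquad\la sfr\le1 .
\]
For the pressure term it is
\[
\la\frac\mm r\,\ell^{-(9+7\eps)(\gamma-1)}\le f\,\ell^{\,5-\alpha-2\eps-(9+7\eps)(\gamma-1)}\le f\ell^{3+\eps}\le s^3f .
\]
The middle inequality is where \eqref{gamma} is needed. This proves b).

For c) we have $\|\rho_d\|_{L^\gamma}\le\ell^3$ and $\|\rho_dv\|_{L^1}\le\mm^{1/2}$. Also $|\Delta(\rho u\otimes u)|\lesssim\rho_d(|v|^2+|u|^2)$, whose integral is $\lesssim\ell^{\alpha/2}=\ell^{5q}$. Finally
\[
\|\Delta u\|_{H^1}^2\la(sf)^2r=s^2\ell^{1+2\eps}f .
\]
By \eqref{drop1} the integral of the right side over a unit time is at most $K^2\ell^\eps$. Since $A\ge1/K$, these bounds imply c).
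\end{proof}

\subsection{The induction}

At each time we order all pieces by decreasing radius, breaking ties by the enumeration of the packets. The increment $\Delta F$ of a piece is taken with respect to the sum of $(\bar\rho,\bar m)$ and all the preceding pieces.

We apply Proposition \ref{prop:step} to the packets in the order of the enumeration. Each time we use part iv), with $E_1=\Delta F$ for the smooth piece and $E_2=\Delta F-\rho_dv\otimes v$ for the droplet. Lemma \ref{lem:nonlinear} provides the required bounds.

We must check that the stress of a child is known before its turn comes. The pieces preceding a smooth piece belong to earlier packets, so $E_1$ is known at once. The field $E_2(t)$ goes to a child of scale $\lambda<2r(t)$. It depends on pieces of radius at least $r(t)$. These belong to packets of scale at least $2r(t)>\lambda$, which have already been treated. So the construction is well defined.

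For every packet, \eqref{identity} now becomes
\begin{equation}\label{exact}
\partial_t(w+\rho_dv)+\dv\Big(\sum_{\text{its pieces}}\Delta F+\sum_{\text{its children}}R'\Big)=\dv R .
\end{equation}

\subsection{Passage to the limit}

Let $(\rho,m)$ be the sum of $(\bar\rho,\bar m)$ and all the pieces, and let $u=m/\rho$. By Lemma \ref{lem:nonlinear} c) and \eqref{count}, the increments are absolutely summable in the four norms of \eqref{close}, with sum $\lesssim\ell_0^q$. The densities are bounded below, so the limits of the velocities and of the convective terms are $u$ and $\rho u\otimes u$. This gives \eqref{close} and the lower bound on $\rho$, with $\theta=q^2/4$.

By \eqref{hypP} the pressures converge in $L^1$. Hence the sum of all the $\Delta F$ is $F(\rho,m)-F(\bar\rho,\bar m)$ in $L^1_{\rm loc}$. By (P1) and (P2), the stress of a packet has norm $\lesssim LA\ell^{1-\eps}$ in $L^1((t,t+1)\times\T^3)$, and this is summable. We may therefore add \eqref{exact} over all packets. The stresses cancel except for $R_0$, and \eqref{root} gives
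\[
\partial_tm+\dv F(\rho,m)=0 .
\]

Let $(\rho_j,m_j)$ be obtained by adding only the pieces of the packets of scale at least $2^{-j}$. This is a Lipschitz solution of the continuity equation with positive density, so it is renormalized. At each time its ordered list of pieces agrees with the full list down to radius $2^{-j}$. The other pieces of both lists come from packets of scale at most $2^{-j/6}$.

Lemma \ref{lem:nonlinear} applies to both lists. So $(\rho_j,m_j)$ and $(\rho,m)$ differ by $\lesssim2^{-jq/6}$ in the four norms of \eqref{close}, uniformly in time. The continuity equation, its renormalized form and the continuity in time all pass to the limit.

\subsection{A continuum of solutions}

Fix two admissible profiles for a slow step, with values $1/3$ and $2/3$ at mid-time. For each droplet we allow either profile in the first step of the slot containing $t_*+1$. There are infinitely many droplets, so there is a continuum of choices. The networks are the same for all of them.

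The construction is local in time. If two versions of a packet agree up to a time $t'\in[t_*+\frac12,t_*+1]$, then their pieces and their children, before the changes in iv), agree up to $t'-C\ell^3$. The errors $E_1$ and $E_2$ involve only one time. Summing over the dyadic scales, all our solutions agree up to the time $t_*+1-C'\ell_0^3>t_*$.

Now take two different choices, and consider the first droplet for which they differ. Let $\ell$ be its scale. Its packet is the same in both constructions. At the middle of the chosen step, its two positions are at distance $s/3$. Let $\mathcal B$ be the ball of radius $\ell^4$ around the first position.

In the first solution $\mathcal B$ contains a mass at least $\mm\ge\ell^6$. In the second solution this droplet does not meet $\mathcal B$. By \eqref{sep}, neither does any droplet with $\ell^3\le\ell'\le\ell^{1/3}$. The larger droplets, the smooth pieces and $\bar\rho$ have total density at most $\ell^{-4}$, so they contribute a mass $\lesssim\ell^8$. The smaller droplets have total mass $\lesssim\ell^{14}$ by \eqref{count}. The two densities therefore differ at a time in $(t_*,t_*+2)$. This proves Theorem \ref{thm:shadow}.\qed

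\section{Proof of Theorem \ref{thm:anomalous}}\label{sec:proof2}

Increase $\gamma$ slightly, keeping $\gamma<11/9$. Then $\gamma>1$, and the potential energy is a continuous function of $\rho\in L^\gamma$ on $\{\rho\ge1/2\}$, bounded on bounded sets.

Suppose that $(\rho,u)$ solves \eqref{NS} with pressure $P/U^2$ and stress $\cS/U$. Then $(\rho,Uu)(Ut,x)$ solves it with $P$ and $\cS$. The energy and the total dissipation are both multiplied by $U^2$. It is therefore enough to treat the rescaled system. We take $U=T^2$ with $T$ large.

Let $\mathfrak a(t)=\min(1,(1-t/T)_+)$, and let $\mathbf e_1,\mathbf e_2$ be the first two coordinate vectors. Consider the shear flow
\[
\bar\rho=1,\qquad\bar u=\mathfrak a(t)\sin(2\pi x_2)\,\mathbf e_1 .
\]
Its convective term vanishes. It is an approximate solution with
\[
\bar E=-\frac{\mathfrak a'(t)}{2\pi}\cos(2\pi x_2)\,(\mathbf e_1\otimes\mathbf e_2+\mathbf e_2\otimes\mathbf e_1)-\frac1U\,\cS(\nabla\bar u).
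\]
Theorem \ref{thm:shadow} applies with $B$ independent of $T$, with $\zeta=C/T$ and with $t_*=T/2$. It gives a continuum of solutions of mass one with $\rho\ge1/2$. They agree up to $T/2$ and are distinct on $[T/2,T]$.

As $T\to\infty$, the bound \eqref{close} gives, uniformly in $t$ and in the solution,
\[
\mathcal E(t)=\frac{\mathfrak a(t)^2}4+o(1),\qquad\int_0^T|\mathcal D|\,dt\le\frac{CT}U=o(1).
\]
The function $\mathcal G(t)=\mathcal E(t)+\int_0^t\mathcal D$ is continuous. On $[0,T/2]$ it is the same for all the solutions. Let $t_0$ be a point where it attains its maximum on that interval. Then $\mathcal G(t_0)\ge\frac14-o(1)$, while $\mathcal G\le\frac1{16}+o(1)$ on $[T/2,T]$. Hence every solution satisfies
\[
\mathcal E(t)+\int_{t_0}^t\mathcal D\le\mathcal E(t_0)\qquad\text{for all }t\in[t_0,T].
\]
Moreover $\mathcal E(t_0)=\frac14+o(1)$ and $\mathcal E(T)=o(1)$. Taking $t_0$ as the initial time and $T$ large in terms of $\vartheta$ proves the theorem.\qed

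\section{Appendix: Notations}

\begin{itemize}
\item $\ell,A,h,Y,R$ are the scale, amplitude, clock, centre and stress of a packet, and $a=A\ell\,\omega_\ell(x-Y)$ is its envelope.
\item $s\approx\ell^{1+\kappa}$ is the next scale, $K=\ell/s$ and $L=|\log\ell|^N$.
\item $\delta=sK^{\eps/2}$ is the level above which the stress of a slot is carried by the droplet. The accuracy of this replacement is $\delta_1=sK^{\eps/4}$.
\item $H_n$ is the stress attached to the slot $I_n$, $G_n$ is the part carried by the droplet, and $D_n$ is what is left.
\item $\mm,X,r,f$ are the mass, centre, radius and step frequency of a droplet.
\item $\la$ denotes an inequality up to a fixed power of $|\log\ell|$.
\end{itemize}

\end{document}
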